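\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\newcommand{\cstar}{\ensuremath{\mathrm C^\ast}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\JS}{\mathcal Z}
\newcommand{\Cu}{\mathcal O}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Th}{\mathrm{Th}}
\newcommand{\Kalg}{\overline K{}_1^{\mathrm{alg}}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Flips, torsion and the UCT]{Strongly self-absorbing \cstar-algebras and approximately inner half-flips, with and without the UCT}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
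We prove rigidity theorems for strongly self-absorbing \cstar-algebras which do not assume the UCT. The only such algebra whose unit has finite order in $K_0$ is $\Cu_2$. The only ones carrying a K-homology class of nonzero index are $\JS$ and $\Cu_\infty$. One of them absorbs another as soon as a matrix algebra over the first contains the second approximately. A finite one satisfies the UCT exactly when it has matrix models whose sizes obey a divisibility bound. The proofs replace the K\"unneth formula by the cyclic symmetry of tensor powers. In the presence of the UCT, we determine completely which unital classifiable \cstar-algebras have approximately inner half-flip.
\end{abstract}

\maketitle

\section{Introduction: the problem and results}

The classifiable \cstar-algebras with approximately inner flip, a property introduced by Effros and Rosenberg \cite{ER}, were determined by Tikuisis \cite{Tik} and by Enders, Schemaitat and Tikuisis \cite{EST}. The most prominent of them are strongly self-absorbing. By \cite{TW} and \cite[Corollary 6.7]{TWW}, the strongly self-absorbing \cstar-algebras in the UCT class are
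\begin{equation}\label{eq:list}
\JS,\quad M_P,\quad \Cu_\infty,\quad \Cu_\infty\otimes M_P,\quad \Cu_2,
\end{equation}
where $M_P\coloneqq\bigotimes_{p\in P}M_{p^\infty}$ for a nonempty set $P$ of primes. (We put $M_\emptyset\coloneqq\C$.) Both classifications compute the effect of the flip by means of the K\"unneth formula. It is a well-known open problem whether \eqref{eq:list} is complete without the UCT; see \cite{QDQ,STW}.

The property that enters into strong self-absorption is weaker than approximately inner flip. A unital \cstar-algebra $A$ has \emph{approximately inner half-flip} if the embeddings
\[
j_1,j_2\colon A\to A\otimes A,\qquad j_1(a)=a\otimes1,\quad j_2(a)=1\otimes a,
\]
are approximately unitarily equivalent. The following calculation shows how this condition interacts with torsion.

\begin{example}\label{ex:cuntz}
Let $q\geq2$ and $O\coloneqq\Cu_{q+1}$. Then $j_1,j_2\colon O\to O\otimes O$ agree on K-theory, but $r([j_1]-[j_2])$ vanishes on $K_*(O;\Z/q)$ only if $q$ divides $r$.

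Indeed, the unit $u_O\in KK(\C,O)$ lies in an exact triangle
\begin{equation}\label{eq:moore}
\C\xrightarrow{\ q\ }\C\xrightarrow{\ u_O\ }O\xrightarrow{\ \partial\ }\C,
\end{equation}
with $\partial$ odd. We have $(\id\otimes\partial)\circ[j_1]=0$, whereas $(\id\otimes\partial)\circ[j_2]=\pm u_O\circ\partial$. Since $q$ annihilates $K_0(O)=\Z/q$, the map $\partial\colon K_1(O;\Z/q)\to K_0(\C;\Z/q)=\Z/q$ is surjective and $u_O\colon K_0(\C;\Z/q)\to K_0(O;\Z/q)$ is injective. So $u_O\circ\partial$ has an element of order $q$ in its range.
\end{example}

With the UCT, an obstruction of this kind can be split off from $K_*(A)$ and examined by itself. Without the UCT, this is not possible. We use the action of $\Z/p$ on $p$-th tensor powers instead. It shows that torsion is nilpotent in a ring attached to any two strongly self-absorbing algebras (Proposition \ref{prop:nil}), and this has the following consequences.

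\begin{thm}\label{thm:UHF}
Let $D$ and $E$ be strongly self-absorbing \cstar-algebras. Let $U$ be a matrix algebra or a UHF algebra, and let $P$ be the set of primes occurring with infinite exponent in its supernatural number. The following are equivalent.
\begin{enumerate}
\item $D$ embeds unitally into the ultrapower $(E\otimes U)_\omega$;
\item $D$ embeds unitally into $E\otimes U$;
\item $E\otimes M_P\cong E\otimes M_P\otimes D$.
\end{enumerate}
In particular, if $D$ embeds unitally into $M_n(E)_\omega$ for some $n$, then $E\cong E\otimes D$.
\end{thm}

For $U$ of infinite type this is contained in \cite{TW}. For other $U$, that result yields only $D$-stability of $E\otimes U^{\otimes\infty}$, which loses all information at the primes dividing $U$.

Theorem \ref{thm:UHF} comes from a statement in KK-theory. The \emph{$p$-height} of an element $x$ of an abelian group $K$ is $h_p(x)\coloneqq\sup\{k:x\in p^kK\}$.

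\begin{thm}\label{thm:KK}
Let $D$ and $E$ be strongly self-absorbing, let $B$ be a separable \cstar-algebra in the UCT class, and let $x\in K_0(B)$ have infinite order. Put $P\coloneqq\{p:h_p(x)=\infty\}$. Suppose that some class in $KK(D,B\otimes E)$ sends $[1_D]$ to $x\times[1_E]$. Then the unital inclusion
\[
E\otimes M_P\to D\otimes E\otimes M_P
\]
is a KK-equivalence.
\end{thm}

\begin{cor}\label{cor:list}
Let $D$ be a strongly self-absorbing \cstar-algebra.
\begin{enumerate}
\item If $[1_D]$ has finite order in $K_0(D)$, then $D\cong\Cu_2$.
\item If some class in $K^0(D)$ pairs nontrivially with $[1_D]$, then $D\cong\JS$ or $D\cong\Cu_\infty$. The same holds if $D$ embeds unitally into a separable UCT algebra $B$ such that $[1_B]$ has infinite order and finite height at every prime.
\item If $D$ is finite, then $D$ satisfies the UCT if and only if there are asymptotically multiplicative u.c.p.\ maps $D\to M_{N_k}$ such that, for every prime $p$ with $[1_D]\notin pK_0(D)$, the exponent of $p$ in $N_k$ is bounded in $k$.
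\end{enumerate}
\end{cor}

For instance, $\JS$ is the only strongly self-absorbing unital subalgebra of $\bigotimes_{p\text{ prime}}M_p$. By (1), $\Cu_2$ is the only strongly self-absorbing algebra which becomes $\Cu_2$ after tensoring with the universal UHF algebra $\mathcal Q$.

\begin{cor}\label{cor:half}
Let $A$ be a separable unital \cstar-algebra with approximately inner half-flip. If $[1_A]$ has finite order, then $A^{\otimes\infty}\cong\Cu_2$, and some finite tensor power of $A$ contains $\Cu_2$ unitally.
\end{cor}

Under the UCT we can describe the half-flip completely. It was observed in \cite{FHRT} that every Kirchberg algebra in standard form has approximately inner half-flip, so the answer must be much larger than the list in \cite{EST}. It depends on the position of the unit.

\begin{thm}\label{thm:half}
Let $A$ be a separable unital \cstar-algebra in the UCT class such that $A\otimes A$ is $\JS$-stable. Write $u\coloneqq[1_A]$, let $T$ be the torsion subgroup of $K_*(A)$, and let $T_p$ be its $p$-primary part. Then $A$ has approximately inner half-flip if and only if $A$ is simple and nuclear, has at most one tracial state, and satisfies one of the following.
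\begin{enumerate}
\item[(a)] $u$ has infinite order and spans $K_*(A)\otimes\Q$, and $p^{h_p(u)}T_p=0$ for every prime $p$ with $h_p(u)<\infty$.
\item[(b)] $u$ has finite order $n$ and is divisible in $K_0(A)$ by every positive integer, and $K_*(A)/T$ is $n$-divisible.
\end{enumerate}
\end{thm}

The hypothesis on $A\otimes A$ is needed only for the ``if'' part. It is automatic for simple nuclear $A$ which is not stably finite, by Kirchberg's dichotomy and $\Cu_\infty$-absorption theorems \cite[Theorems 4.1.10 and 7.2.6]{Ror}.

\begin{example}
Let $A$ be a unital classifiable algebra with unique trace, $K_0(A)=\Z\oplus\Z/2$, $[1_A]=(1,0)$ and $K_1(A)=0$. Then $M_n(A)$ has approximately inner half-flip exactly when $n$ is even. By \cite{EST}, none of these algebras has approximately inner flip.
\end{example}

These results fall short of showing that \eqref{eq:list} is complete. They do not prove that finite strongly self-absorbing algebras are quasidiagonal, and Theorem \ref{thm:KK} gives no information at the primes in $P$.

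The argument for Proposition \ref{prop:nil} is adapted from the proof by Mathew, Naumann and Noel \cite{MNN} of May's nilpotence conjecture, and uses Atiyah's power operations \cite{AtP}. Dadarlat and Pennig \cite{DP} showed that the K-theory of a strongly self-absorbing algebra is a commutative ring spectrum, and Corollary \ref{cor:list}(1) can also be reached by combining their work with \cite{MNN}. The other UCT-free statements use a bivariant version, which we prove directly. Permutation actions on tensor powers were studied in KK-theory in \cite{Izu,CEKN,KN}.

\subsection*{Conventions}
Tensor products are minimal. Kasparov products are written as compositions, and $\simeq$ denotes KK-equivalence. For unital $A$, the class of the unit in $KK(\C,A)$ is $u_A$. We set $K_*(A;\Z/q)\coloneqq K_*(A\otimes\Cu_{q+1})$. This group is annihilated by $q$, since $KK(\Cu_{q+1},\Cu_{q+1})\cong\Z/q$.

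We use the following facts about a strongly self-absorbing algebra $D$. It is simple and nuclear, and either purely infinite or stably finite with a unique trace \cite{TW}. It is $\JS$-stable and $K_1$-injective \cite{Win}. Consequently, any two unital $^*$-homomorphisms $D\to D\otimes D$ are asymptotically unitarily equivalent by a path starting at $1$ \cite[Theorem 2.2]{DW}. In particular, $j_1$ and $j_2$ are homotopic, and
\begin{equation}\label{eq:idem}
u_D\otimes\id_D=\id_D\otimes u_D\in KK(D,D\otimes D)\quad\text{is invertible.}
\end{equation}

\section{A ring attached to two strongly self-absorbing algebras}

Throughout this section and the next, $D$ and $E$ are strongly self-absorbing. Let
\[
I\coloneqq\{f\in C_0([0,1),D):f(0)\in\C1\},\qquad\varepsilon\colon I\to\C,\quad\varepsilon(f)\coloneqq f(0).
\]
This is the mapping cone of $\C\to D$. Hence $u_D\circ\varepsilon=0$, and for separable $Y$ the class $u_D\otimes\id_Y$ is invertible if and only if $I\otimes Y\simeq0$. In particular, $I\otimes D\simeq0$.

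\begin{lemma}\label{lem:coidem}
The classes $\varepsilon\otimes\id_I$ and $\id_I\otimes\varepsilon$ in $KK(I\otimes I,I)$ are invertible and equal.
\end{lemma}

\begin{proof}
Both maps are semisplit surjections whose kernel is isomorphic to the suspension of $I\otimes D$, so both are invertible.

For $f\in KK_*(I,D)$, the class
\[
(\id_D\otimes u_D)\circ f=(f\otimes\id_D)\circ(\id_I\otimes u_D)
\]
factors through $I\otimes D$. Thus $f=0$ by \eqref{eq:idem}. It follows that $KK_*(I\otimes I,D)=0$, so composition with $\varepsilon$ is injective on $KK(I\otimes I,I)$. It sends both of our classes to $\varepsilon\otimes\varepsilon$.
\end{proof}

For $k\geq1$, we therefore have KK-equivalences
\[
a_k\coloneqq\varepsilon^{\otimes(k-1)}\otimes\id\colon I^{\otimes k}\to I,\qquad
b_k\coloneqq u_E^{\otimes(k-1)}\otimes\id\colon E\to E^{\otimes k}.
\]

\begin{defn}
Let $\Lambda\coloneqq KK(I,E)$, with the product determined by
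\[
z\otimes w=b_2\circ(zw)\circ a_2.
\]
\end{defn}

Applying the definition twice gives
\[
b_3\circ((zw)v)\circ a_3=z\otimes w\otimes v=b_3\circ(z(wv))\circ a_3,
\]
so the product is associative. It is commutative, because the flip fixes $a_2$ and $b_2$ by Lemma \ref{lem:coidem} and \eqref{eq:idem}. Its unit is $1\coloneqq u_E\circ\varepsilon$. By induction,
\begin{equation}\label{eq:power}
z^{\otimes k}=b_k\circ z^k\circ a_k.
\end{equation}

\begin{lemma}\label{lem:action}
If an integer $m$ is invertible in $\Lambda$, then it is invertible in $KK(I\otimes E,I\otimes E)$. If $1=0$ in $\Lambda$, then $I\otimes E\simeq0$.
\end{lemma}

\begin{proof}
The map
\[
z\mapsto(\id_I\otimes b_2^{-1})\circ(\id_I\otimes z\otimes\id_E)\circ(a_2^{-1}\otimes\id_E)
\]
from $\Lambda$ to $KK(I\otimes E,I\otimes E)$ is additive. By Lemma \ref{lem:coidem}, it sends $1$ to the identity.
\end{proof}

\begin{remark}
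For $D=\Cu_2$ we have $I\simeq\C$, and $\Lambda$ is the usual ring $K_0(E)$. For $E=\JS$ it is the K-homology group $K^0(I)$. Everything so far is formal, and formal arguments cannot exclude torsion in the unit of $\Lambda$: the derived category of the ring $\Z\times\Z/p$ contains an idempotent algebra annihilated by $p$. The next section uses a property specific to complex K-theory.
\end{remark}

\section{Cyclic permutations and torsion}

Fix a prime $p$ and put $G\coloneqq\Z/p$. Its representation ring is $R(G)=\Z[t]/(t^p-1)$, and
\[
\rho\coloneqq1+t+\dots+t^{p-1}
\]
is the regular representation. We let $G$ permute the factors of $p$-th tensor powers cyclically. All other algebras carry the trivial action unless one is specified.

We use the theorem that $A\mapsto A^{\otimes p}$ extends to a functor
\[
N\colon KK\to KK^G
\]
on separable \cstar-algebras, with $N([\varphi])=[\varphi^{\otimes p}]$ for $^*$-homomorphisms $\varphi$. This is proved in \cite{CEKN}, extending the case $p=2$ in \cite{Izu}. The functor is not additive, but $N(0)=0$, since a zero class factors through the zero algebra. Every KK-class is a composite of $^*$-homomorphisms and inverses of $^*$-homomorphisms. Hence forgetting the action turns $N(z)$ into $z^{\otimes p}$.

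\begin{lemma}\label{lem:norm}
For $z\in KK(A,B)$ and $m\geq1$,
\[
N(mz)=\Big(m+\frac{m^p-m}{p}\,\rho\Big)\cdot N(z).
\]
\end{lemma}

\begin{proof}
The class $m\cdot\id_B$ is the map $b\mapsto1\otimes b$ into $M_m\otimes B$, followed by the inverse of $b\mapsto e_{11}\otimes b$. The $p$-th tensor power of the second map is a corner embedding. Its inverse in $KK^G$ is the Morita equivalence given by $(\C^m)^{\otimes p}\otimes B^{\otimes p}$. Thus $N(m\cdot\id_B)$ is multiplication by the representation $(\C^m)^{\otimes p}$. The standard basis of this representation has $m$ fixed points and $(m^p-m)/p$ free orbits.
\end{proof}

\begin{lemma}\label{lem:free}
Let $a\colon X\to X'$ and $b\colon Y'\to Y$ be equivariant $^*$-homomorphisms of separable $G$-\cstar-algebras which are non-equivariant KK-equivalences. If $S$ is a finite free $G$-CW complex, then
\[
KK^G_*(X',Y'\otimes C(S))\to KK^G_*(X,Y\otimes C(S)),\qquad w\mapsto(b\otimes\id)\circ w\circ a,
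\]
is an isomorphism.
\end{lemma}

\begin{proof}
The skeleta of $S$ give equivariantly semisplit extensions whose ideals are finite sums of algebras $C(G)\otimes C_0(\mathbb R^k)$. For these coefficients, the adjunction between restriction and induction \cite{MN} gives a natural isomorphism
\[
KK^G_*(X,Y\otimes C(G)\otimes C_0(\mathbb R^k))\cong KK_{*+k}(X,Y).
\]
The claim follows from the five lemma, by induction over the skeleta.
\end{proof}

\begin{lemma}\label{lem:lens}
Let $h\geq1$, let $S$ be the unit sphere in the representation $t^{\oplus ph}$, and let $w\in\Lambda$. If the class $(\rho\cdot w)\otimes u_{C(S)}$ vanishes in $KK^G(I,E\otimes C(S))$, then $w\in p^h\Lambda$.
\end{lemma}

\begin{proof}
The action on $S$ is free; let $L\coloneqq S/G$ be the lens space. The Green--Julg theorem and the Morita equivalence of $C(S)\rtimes G$ with $C(L)$ give
\[
KK^G(I,E\otimes C(S))\cong KK(I,E\otimes C(L)).
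\]
Our class corresponds to $w\otimes\rho_L$, where $\rho_L$ is the image of $\rho$ in
\[
K^0(L)=K^0_G(S)=R(G)/\big((1-t)^{ph}\big).
\]
For the last equality, see \cite[Section 2.7]{AtK}.

Since $(1-t)^p\in pR(G)$, we have $(1-t)^{ph}\in p^hR(G)$. Taking the coefficient of $t$ in the basis $1,t,\dots,t^{p-1}$ therefore defines a group homomorphism $K^0(L)\to\Z/p^h$ with $\rho_L\mapsto1$. Put $O\coloneqq\Cu_{p^h+1}$. By the UCT for $C(L)$, this homomorphism is induced by a class in $KK(C(L),O)$. Composing with that class, we get $w\otimes u_O=0$ in $KK(I,E\otimes O)$. Finally, \eqref{eq:moore} gives an exact sequence
\begin{equation}\label{eq:bock}
\Lambda\xrightarrow{\ p^h\ }\Lambda\xrightarrow{\ \cdot\,\otimes u_O\ }KK(I,E\otimes O).
\end{equation}
Hence $w\in p^h\Lambda$.
\end{proof}

\begin{prop}\label{prop:nil}
Every torsion element of $\Lambda$ is nilpotent. More precisely, if $h\geq1$ and $p^hz=0$, then $p^{h-1}z^{p+2}=0$.
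\end{prop}

\begin{proof}
The second assertion, applied $h$ times, shows that $p$-primary elements are nilpotent. The first assertion follows, as $\Lambda$ is commutative.

So suppose that $mz=0$ with $m=p^h$, and put $c\coloneqq(m^p-m)/p$. Consider
\[
X\coloneqq I^{\otimes p}\otimes I,\qquad Y\coloneqq E^{\otimes p}\otimes E,\qquad y\coloneqq N(z)\otimes z\in KK^G(X,Y),
\]
where $G$ permutes the first $p$ factors and fixes the last one. From the last factor we see that $my=0$. From the first $p$ factors and Lemma \ref{lem:norm} we see that $(m+c\rho)\cdot y=0$. Therefore
\begin{equation}\label{eq:crho}
c\rho\cdot y=0.
\end{equation}

The maps $a\coloneqq a_{p+1}\colon X\to I$ and $b\coloneqq b_{p+1}\colon E\to Y$ are given by equivariant $^*$-homomorphisms. We may thus form
\[
y'\coloneqq b\circ z^{p+1}\circ a\in KK^G(X,Y).
\]
By \eqref{eq:power}, the classes $y$ and $y'$ agree after forgetting the action. Multiplication by $\rho$ depends only on the underlying non-equivariant class: $\rho\cdot y$ is the composite
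\[
X\to C(G)\otimes X\xrightarrow{\ \id\otimes y\ }C(G)\otimes Y\to\mathbb K(\ell^2G)\otimes Y\simeq Y,
\]
and $\id_{C(G)}\otimes y$ is induced from the restriction of $y$ to the trivial group. So $\rho\cdot y=\rho\cdot y'$, and \eqref{eq:crho} becomes
\[
b\circ(\rho\cdot cz^{p+1})\circ a=0.
\]

Let $S$ be as in Lemma \ref{lem:lens}, and tensor this equation with $u_{C(S)}$. By Lemma \ref{lem:free}, we can then cancel $a$ and $b$. Lemma \ref{lem:lens} gives $cz^{p+1}\in p^h\Lambda$. Multiplying by $z$, we obtain $cz^{p+2}=0$. Since $c=p^{hp-1}-p^{h-1}$ and $hp-1\geq h$, this says that $p^{h-1}z^{p+2}=0$.
\end{proof}

\section{Proofs of Theorems \ref{thm:UHF} and \ref{thm:KK}}

We will use the following consequence of the Milnor sequence \cite[Section 21.5]{Bla}. If $Y$ is separable and nuclear, and every prime in a set $P$ is invertible in $KK(Y,Y)$, then $Y\to Y\otimes M_P$ is a KK-equivalence. Indeed, $Y\otimes M_P$ is an inductive limit of matrix algebras over $Y$ along KK-equivalences.

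\begin{proof}[Proof of Theorem \ref{thm:KK}]
Since $u_D\circ\varepsilon=0$, the hypothesis gives
\begin{equation}\label{eq:killed}
(x\otimes u_E)\circ\varepsilon=0\quad\text{in }KK(I,B\otimes E).
\end{equation}

As $x$ has infinite order, there is a homomorphism $K_0(B)\to\Q$ with $x\mapsto1$. It lifts to $KK(B,\mathcal Q)$ by the UCT for $B$. Hence \eqref{eq:killed} shows that the unit of the ring attached to the pair $(D,\mathcal Q\otimes E)$ is zero. By Lemma \ref{lem:action},
\begin{equation}\label{eq:rational}
I\otimes E\otimes\mathcal Q\simeq0.
\end{equation}

Next let $p\notin P$ and $k\coloneqq h_p(x)+1$. Then $x$ is nonzero in $K_0(B)/p^kK_0(B)$. Since $\Z/p^k$ is injective as a module over itself, some homomorphism $K_0(B)\to\Z/p^k$ is nonzero on $x$. After rescaling, it sends $x$ to $p^j$ with $j<k$. Lift it to $KK(B,\Cu_{p^k+1})$. Then \eqref{eq:killed} and \eqref{eq:bock} give $p^j\cdot1\in p^k\Lambda$. Thus
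\[
p^j(1-pw)=0\quad\text{for some }w\in\Lambda.
\]
By Proposition \ref{prop:nil}, the element $1-pw$ is nilpotent, so $p$ is invertible in $\Lambda$. By Lemma \ref{lem:action}, it acts invertibly on $I\otimes E$.

It follows that every prime acts invertibly on $I\otimes E\otimes M_P$. This algebra is therefore KK-equivalent to $I\otimes E\otimes M_P\otimes\mathcal Q$, which is KK-contractible by \eqref{eq:rational}. This is the assertion.
\end{proof}

To apply this to ultrapowers, we use the half-flip to join approximate embeddings into a continuous family.

\begin{lemma}\label{lem:asymptotic}
Let $D$ be strongly self-absorbing and let $C$ be separable and unital. If $D$ embeds unitally into $C_\omega$, then some class in $KK(D,C\otimes C)$ sends $[1_D]$ to $[1_{C\otimes C}]$.
\end{lemma}

\begin{proof}
By the Choi--Effros theorem, there are asymptotically multiplicative u.c.p.\ maps $\varphi_n\colon D\to C$. Let $(\gamma_s)_{s\in[0,1]}$ be a homotopy of unital $^*$-homomorphisms $D\to D\otimes D$ from $j_1$ to $j_2$. Define u.c.p.\ maps $D\to C\otimes C$ by
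\[
\Phi_t\coloneqq\begin{cases}
(\varphi_n\otimes\varphi_n)\circ\gamma_{t-2n},&t\in[2n,2n+1],\\
(\varphi_{n+1}\otimes\varphi_n)\circ\gamma_{2n+2-t},&t\in[2n+1,2n+2].
\end{cases}
\]
The formulas agree at the endpoints, where $\Phi_{2n}=\varphi_n\otimes1$ and $\Phi_{2n+1}=1\otimes\varphi_n$. The tensor products of the $\varphi_n$ occurring here are asymptotically multiplicative, uniformly on compact subsets of $D\otimes D$. So $(\Phi_t)$ is a unital asymptotic morphism. Since $D$ is nuclear, it defines a class in $KK(D,C\otimes C)$ \cite[Section 25.6]{Bla}, and this class preserves the unit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:UHF}]
The implications (3) $\Rightarrow$ (2) $\Rightarrow$ (1) are clear, as $M_P$ embeds unitally into $U$.

Assume (1). Lemma \ref{lem:asymptotic} and the isomorphism $E\otimes E\cong E$ give a unit-preserving class in $KK(D,U\otimes U\otimes E)$. The unit of $U\otimes U$ has infinite order in $K_0$, and it has infinite height exactly at the primes in $P$. By Theorem \ref{thm:KK}, the unital inclusion $E\otimes M_P\to D\otimes E\otimes M_P$ is a KK-equivalence.

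If $E$ is purely infinite, these algebras are isomorphic by the Kirchberg--Phillips theorem \cite[Theorem 8.4.1]{Ror}. If $E$ is finite, then $(E\otimes U)_\omega$ has a trace, so $D$ is finite as well. Both algebras are then finite and strongly self-absorbing. Schafhauser's theorem \cite{Sch} states that two such algebras are isomorphic if they are KK-equivalent in a unit-preserving way. Neither classification theorem requires the UCT.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:list}]
(1) Suppose that $n[1_D]=0$ with $n\geq1$. Then $D$ has no trace, so it is purely infinite. As the unit of $M_n(D)$ has trivial class, $M_n(D)$ contains $\Cu_2$ unitally. Theorem \ref{thm:UHF} gives $D\cong D\otimes\Cu_2$, which is $\Cu_2$ by \cite{KP}.

(2) Apply Theorem \ref{thm:KK} with $E=\JS$. In the first case, take $B=\C$ and let $x$ be the nonzero index. In the second, take $x=[1_B]$. In either case $P=\emptyset$, so $D\simeq\C$. Hence $D$ is an algebra from \eqref{eq:list} with $K_0(D)=\Z$.

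(3) Suppose that the maps exist, and let $U$ have supernatural number $\operatorname{lcm}_kN_k$. Then $D$ embeds unitally into $(\JS\otimes U)_\omega$. By Theorem \ref{thm:UHF}, $D\otimes M_P\simeq M_P$, where $P$ is the set of primes whose exponents in the $N_k$ are unbounded. Every $p\in P$ divides $[1_D]$. The additive map
\[
K_0(D)\to KK(D,D),\qquad y\mapsto(u_D\otimes\id)^{-1}\circ(y\otimes\id),
\]
sends $[1_D]$ to the identity, so every $p\in P$ is invertible in $KK(D,D)$. Hence $D\simeq D\otimes M_P\simeq M_P$, and $D$ satisfies the UCT.

Conversely, a finite algebra in \eqref{eq:list} is some $M_P$ or is $\JS$. For $M_P$, take the conditional expectations onto an increasing sequence of matrix subalgebras with dense union. For $\JS$, first embed it unitally into $\bigotimes_pM_p$, and do the same there.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:half}]
The algebra $A^{\otimes\infty}$ is strongly self-absorbing \cite[Proposition 1.9]{TW}, and its unit has finite order in $K_0$. So it is $\Cu_2$ by Corollary \ref{cor:list}(1). The last claim follows from semiprojectivity of $\Cu_2$.
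\end{proof}

\section{The half-flip and the K\"unneth formula}

In this section, $A$ is a separable unital \cstar-algebra in the UCT class, and $u$, $T$ and $T_p$ are as in Theorem \ref{thm:half}. Recall that total K-theory consists of $K_*(A)$ together with the groups $K_*(A;\Z/q)$. It suffices to consider prime powers $q$.

For $y$ in total K-theory and $e\in K_0(A)=KK(\C,A)$, write $y\times e$ and $e\times y$ for the images of $y$ under $\id\otimes e$ and $e\otimes\id$. Thus
\[
(j_1)_*y=y\times u,\qquad(j_2)_*y=u\times y.
\]
The K\"unneth map $K_*(A)\otimes K_*(A)\to K_*(A\otimes A)$ is injective. So $j_1$ and $j_2$ agree on $K_*(A)$ if and only if
\begin{equation}\label{eq:sym}
x\otimes u=u\otimes x\quad\text{in }K_*(A)\otimes K_*(A),\text{ for all }x\in K_*(A).
\end{equation}
As $u$ is even, the sign in \cite[Lemma 1.4]{EST} does not appear here.

\begin{lemma}\label{lem:basic}
Let $K$ be an abelian group and let $v\in K$ have $p$-height $h<\infty$. Then there are a homomorphism $\phi\colon K\to C$ and an element $e\in K$ such that $\phi(e)=1$ and $\phi(v)$ is $p^h$ times a unit, where either
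\begin{enumerate}
\item $C=\Z/p^a$ with $a>h$, and $e$ has order $p^a$; or
\item $C=\Z_p$, the group of $p$-adic integers.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a $p$-basic subgroup $\bigoplus_i\langle e_i\rangle$ of $K$ \cite[Section 32]{Fuchs}. Each $e_i$ has infinite or $p$-power order, and
\[
K/p^kK=\bigoplus_i\langle e_i\rangle/p^k\langle e_i\rangle\quad\text{for all }k.
\]
Some coordinate of $v$ is nonzero for $k=h+1$, while all coordinates vanish for $k=h$. Let $e$ be the corresponding generator, and let $\phi$ be the inverse limit over $k$ of the projections onto this coordinate.
\end{proof}

\begin{prop}\label{prop:necessary}
If $j_1$ and $j_2$ agree on total K-theory, then \textup{(a)} or \textup{(b)} of Theorem \ref{thm:half} holds.
\end{prop}

\begin{proof}
We first show that if $h\coloneqq h_p(u)<\infty$, then $u$ has infinite order and $p^hT_p=0$. Apply Lemma \ref{lem:basic} to $u\in K_0(A)$.

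Suppose that case (1) occurs, and put $O\coloneqq\Cu_{p^a+1}$. By the UCT, there are classes $\hat\phi\in KK(A,O)$ inducing $\phi$ and $\iota\in KK(O,A)$ sending $[1_O]$ to $e$. Then $\hat\phi\circ\iota=\id_O$, and so
\[
(\hat\phi\otimes\hat\phi)\circ([j_1]-[j_2])\circ\iota=\phi(u)\,([j_1^O]-[j_2^O]),
\]
where $j_1^O,j_2^O$ are the two embeddings for $O$. The left side vanishes on total K-theory. Since $\phi(u)\neq0$ in $\Z/p^a$, this contradicts Example \ref{ex:cuntz}.

So case (2) occurs, and in particular $u$ has infinite order. Let $x\in K_i(A)$ have order $q$, a nontrivial power of $p$. Put $O\coloneqq\Cu_{q+1}$ and let $\hat\phi\in KK(A,O)$ induce $\phi$ modulo $q$. Choose $y\in K_{i+1}(A;\Z/q)$ with Bockstein $x$. We can arrange that $\hat\phi_*y=0$, as follows.

If $i=0$, the Bockstein map $K_1(O;\Z/q)\to K_0(O)$ is injective. It sends $\hat\phi_*y$ to the reduction of $\phi(x)$, which is zero because $\Z_p$ is torsion-free. If $i=1$, the group $K_0(O;\Z/q)$ is generated by the reduction of $\hat\phi_*e$. We may then subtract from $y$ a multiple of the reduction of $e$, which does not change its Bockstein.

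Now apply $\id\otimes\hat\phi$ to the equation $y\times u=u\times y$. This gives
\[
(\id\otimes u_O)_*(p^hy)=0\quad\text{in }K_*(A\otimes O;\Z/q).
\]
By \eqref{eq:moore}, the kernel of $(\id\otimes u_O)_*$ is $q\,K_*(A;\Z/q)=0$. Hence $p^hy=0$, and so $p^hx=0$. This proves the claim.

If $u$ has infinite order, then tensoring \eqref{eq:sym} with $\Q$ shows that $u$ spans $K_*(A)\otimes\Q$. Together with the claim, this is (a).

Suppose that $u$ has finite order $n$. By the claim, all its heights are infinite, so it is divisible by every positive integer. Assume that $K_*(A)/T$ is not $p$-divisible for some prime $p$ dividing $n$. Lemma \ref{lem:basic}, applied to this torsion-free group, yields $\phi\colon K_*(A)\to\Z_p$ and $e\in K_*(A)$ with $\phi(e)=1$. Necessarily $\phi(u)=0$. Applying $\phi\otimes\id$ to $e\otimes u=u\otimes e$ gives $1\otimes u=0$ in $\Z_p\otimes K_*(A)$. This is impossible, since $\Z_p$ is flat and $\Z_p\otimes\langle u\rangle\neq0$. So (b) holds.
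\end{proof}

\begin{prop}\label{prop:sufficient}
If \textup{(a)} or \textup{(b)} of Theorem \ref{thm:half} holds, then $j_1$ and $j_2$ agree on total K-theory.
\end{prop}

\begin{proof}
We use one computation several times. If $u=me$ and $my=ru$ for an integer $m$ and a scalar $r$, then
\begin{equation}\label{eq:trick}
y\times u=(my)\times e=rm\,(e\times e)=e\times(my)=u\times y.
\end{equation}
The same holds with $\otimes$ in place of $\times$.

Fix a prime $p$, put $h\coloneqq h_p(u)$, and let $K\coloneqq K_*(A)\otimes\Z_{(p)}$. Localizing does not change the $p$-height of $u$. If $h<\infty$, we are in case (a), and we claim that
\begin{equation}\label{eq:bounded}
p^hK=\Z_{(p)}u.
\end{equation}
Write $u=p^he$. If the image of $e$ in $K/T_p$ were divisible by $p$, then $u$ would lie in $p^{h+1}K$, because $p^hT_p=0$. So this image generates the rank one torsion-free $\Z_{(p)}$-module $K/T_p$. This gives \eqref{eq:bounded}.

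We now verify \eqref{eq:sym}, which can be done after localizing at each prime. Let $x\in K$. In case (a), there is $k\leq h$ with $p^kx\in\Z_{(p)}u$. For finite $h$ this is \eqref{eq:bounded}, and for infinite $h$ it holds because $u$ spans $K\otimes\Q$. So \eqref{eq:trick} applies with $m=p^k$. In case (b), there is nothing to prove unless $p$ divides $n$. Then $x=nx'+x''$ with $x''$ torsion. Since $nu=0$ and $u$ is divisible by the order of $x''$, both $x\otimes u$ and $u\otimes x$ vanish.

Finally, let $q$ be a power of $p$ and let $y\in K_i(A;\Z/q)$. If $h=\infty$, then $u\in qK_0(A)$, so $y\times u=0=u\times y$. Suppose that $h<\infty$. By the UCT, $A$ is KK-equivalent to a direct sum of two algebras, each with K-theory in a single degree. Hence
\[
K_i(A;\Z/q)\cong K_i(A)/qK_i(A)\ \oplus\ \{x\in K_{i+1}(A):qx=0\},
\]
where the first summand is the image of reduction modulo $q$. The second summand is annihilated by $p^h$. By \eqref{eq:bounded}, $p^hy$ is therefore an integer multiple of the reduction of $u$. Now \eqref{eq:trick} applies with $m=p^h$.
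\end{proof}

\section{Proof of Theorem \ref{thm:half}}

We use the classification of embeddings \cite[Theorem B]{CGSTW}. Let $A$ be unital, separable and nuclear with the UCT, and let $B$ be unital, simple, separable, nuclear and $\JS$-stable. Then two unital embeddings $A\to B$ are approximately unitarily equivalent if and only if they agree on total K-theory, on traces, and on
\[
\Kalg(A)\coloneqq U_\infty(A)/\overline{[U_\infty(A),U_\infty(A)]}.
\]
If $B$ has no traces, agreement on total K-theory suffices. If $A$ has a unique trace $\tau$, there is an exact sequence
\begin{equation}\label{eq:thomsen}
\mathbb R\xrightarrow{\ \Th\ }\Kalg(A)\to K_1(A)\to0,
\end{equation}
where $\Th(\tau(a))=[e^{2\pi ia}]$ for self-adjoint $a\in M_n(A)$, with the unnormalized trace.

\begin{proof}[Proof of Theorem \ref{thm:half}]
Suppose that $A$ has approximately inner half-flip. Then $A$ is simple and nuclear, by the arguments of \cite{ER}; see \cite{KP} and \cite[Theorem 1.6]{TW}. For tracial states $\tau_1,\tau_2$, we have
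\[
\tau_1=(\tau_1\otimes\tau_2)\circ j_1=(\tau_1\otimes\tau_2)\circ j_2=\tau_2.
\]
Approximately unitarily equivalent maps agree on total K-theory, so Proposition \ref{prop:necessary} gives (a) or (b).

Conversely, suppose that $A$ satisfies the stated conditions. By Proposition \ref{prop:sufficient}, $j_1$ and $j_2$ agree on total K-theory. If $A$ has no trace, then neither does $A\otimes A$, and we are done.

So let $\tau$ be the unique trace on $A$. Then $u$ has infinite order, so (a) holds. The maps $j_1$ and $j_2$ agree on traces, and it remains to compare them on $\Kalg(A)$.

For a unitary $w$ and a projection $f$ in matrix algebras over $A$, put
\[
[w]\times[f]\coloneqq[w\otimes f+1\otimes(1-f)]\in\Kalg(A\otimes A).
\]
This is additive in each variable, and it is unchanged when $f$ is stabilized or conjugated by a unitary. It thus extends to a bilinear pairing of $\Kalg(A)$ with $K_0(A)$. Define the pairing in the opposite order in the same way. For $s\in\mathbb R$ and $e\in K_0(A)$, we have
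\[
\Th(s)\times e=\Th(s\,\tau(e))=e\times\Th(s).
\]

Let $y\in\Kalg(A)$. By (a), its image in $K_1(A)$ has some finite order $m$, and the exponent of each prime $p$ in $m$ is at most $h_p(u)$. Hence $u=me$ for some $e\in K_0(A)$. By \eqref{eq:thomsen}, $my=\Th(s)$ for some $s\in\mathbb R$. Therefore
\[
(j_1)_*y=y\times u=(my)\times e=\Th(s/m)=e\times(my)=u\times y=(j_2)_*y.
\]
The classification of embeddings now shows that $j_1$ and $j_2$ are approximately unitarily equivalent.
\end{proof}

\end{document}
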